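\documentclass{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathrm{E}}
\newcommand\RE{\R_{\E}}
\newcommand\Oo{\mathcal{O}}
\newcommand\Pp{\mathcal{P}}
\newcommand\U{\mathcal{U}}
\newcommand\eps{\varepsilon}
\newcommand\inv{^{\mathrm{inv}}}

\title{Hardy fields, interpolation and o-minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

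\begin{document}

\begin{abstract}
  The germs lying in every maximal Hardy field form a field $\E$,
  introduced by Boshernitzan as a canonical enlargement of Hardy's
  orders of infinity. It is closed under composition, but it was not
  known whether it is closed under compositional inversion. We prove
  that it is, and that $\E$ is in fact the Hardy field of an o-minimal
  structure. Both results come from an interpolation theorem: every
  countable Hardy field can be enlarged by a germ taking prescribed
  values at infinitely many points of a prescribed sequence tending to
  infinity.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Hardy field} is a field of germs at $+\infty$ of real functions
which is closed under differentiation \cite{Ros83}. A germ belonging to
some Hardy field is called \emph{hardian}. Such a germ never
oscillates, but the difference of two of them may, and so there are
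many different maximal Hardy fields. Boshernitzan \cite{Bos81,Bos82}
singled out their intersection $\E$, namely the field of the germs that
can be adjoined to every Hardy field. He showed that $\E$ contains
Hardy's logarithmico-exponential functions, that it is closed under
integration and composition, and that its elements are differentially
algebraic.

A great deal has since been learned about maximal Hardy fields.
Aschenbrenner, van den Dries and van der Hoeven proved that they have
the same elementary theory as the differential field of transseries
\cite{ADH24a} and that they have no countable gaps \cite{ADH23}. They
also confirmed Boshernitzan's conjecture that the maximal
\emph{analytic} Hardy fields have the same intersection $\E$
\cite{ADH24b}.

One basic question on $\E$ is as old as the theorem on composition and,
to the best of our knowledge, has remained open. If $\varphi\in\E$ tends
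to $+\infty$, does its compositional inverse $\varphi\inv$ belong to
$\E$? The inverse is hardian. However, the argument for composition
transports a maximal Hardy field along one of its own elements, and to
use it for $\varphi\inv$ one would have to know the conclusion
beforehand. We answer the question through a description of $\E$ in
which derivatives do not appear.

\begin{thmA}[\ref{thm:criterion}, \ref{thm:group}]
  The germ of a real function $\varphi$ belongs to $\E$ if and only if,
  for every hardian germ $h$, the difference $\varphi-h$ is eventually
  zero or eventually non-zero. The elements of $\E$ that tend to
  $+\infty$ form a group under composition.
\end{thmA}

Inversion is only the first instance of a much stronger closure
property. Call a set $S\subseteq\R^{n}$ \textbf{non-oscillating} if,
whenever $f_{1},\dots,f_{n}$ lie in a common Hardy field, the point
$(f_{1}(x),\dots,f_{n}(x))$ is eventually inside $S$ or eventually
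outside $S$.

\begin{thmB}[\ref{thm:omin}, \ref{prop:model}, \ref{thm:germs}]
  The non-oscillating sets are exactly the definable sets of an
  o-minimal expansion $\RE$ of the real field. Every maximal Hardy
  field is an elementary extension of $\RE$, and the field of germs of
  the unary functions definable in $\RE$ is $\E$.
\end{thmB}

Thus $\E$ is closed under every first order construction applied to its
elements, for instance under solving systems of nested implicit
equations. Theorem B is also a test for o-minimality, since any family
of non-oscillating sets generates an o-minimal structure. As an
illustration, we recover in a few lines the o-minimality of the real
exponential field \cite{Wil96} and of the Pfaffian closure of the real
field \cite{Wil99,Spe99} (Corollary \ref{cor:rolle}).

Both theorems rest on the following result. Given a Hardy field $H$, a
germ is \textbf{$H$-hardian} if it belongs to a Hardy field containing
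$H$.

\begin{thmC}[\ref{thm:interpolation}]
  Let $H$ be a countable Hardy field and let $(x_{k})$, $(y_{k})$ be
  sequences of real numbers with $x_{k}\to+\infty$. There is an
  $H$-hardian germ $h$ such that $h(x_{k})=y_{k}$ for infinitely many
  $k$.
\end{thmC}

The closest earlier result is the gap filling theorem of \cite{ADH23},
which places a hardian germ between two given countable subsets $A<B$
of a Hardy field. It extends constructions of fast growing germs by
Sj\"odin \cite{Sjo71} and Boshernitzan \cite{Bos86}. The germs obtained
there satisfy inequalities, whereas Theorems A and B need exact values.

\medskip

The proof of Theorem C borrows its picture of paths from the construction of the
surreal derivation by Berarducci and Mantova \cite{BM18}. They compute
the derivative of a surreal number along \emph{paths}, in the sense of
Schmeling \cite{Sch01}, which descend through its nested exponentials.
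From some point on, each path has the shape
$b\pm\exp(\tilde b\pm\exp(\cdots))$. The products of terms along
different paths are compared by means of one inequality, which says
that $\log f'-\log g'$ is negligible with respect to $f-g$ when $f$,
$g$ and $f-g$ are positive infinite.

The points $(x_{k},y_{k})$ have no derivative, but along an ultrafilter
they determine a cut in a maximal Hardy field $M\supseteq H$. We attach
a path to this cut. It describes the functions close to the cut as
\begin{equation}\label{eq:shape}
  h=b_{0}\pm\exp\left(b_{1}\pm\int\exp\left(b_{2}\pm\int\exp(\cdots)\right)\right)
\end{equation}
with $b_{i}\in M$. Proposition \ref{prop:path}(1) is the form taken by
the above inequality for cuts, and we prove it as in \cite{BM18}, by
differentiating a decreasing exponential. The derivatives of $h$ are
polynomials in the exponentials occurring in \eqref{eq:shape}. The
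inequality separates the monomials of these polynomials, so that every
differential polynomial in $h$ has a dominant term.

We then read the path backwards. We stop \eqref{eq:shape} at a finite
depth and regard the innermost function as a control. The dominant term
survives, \emph{pointwise}, when the control is moved from one side of
its cut to the other. During this motion the graph of $h$ sweeps across
one of the points $(x_{k},y_{k})$, so a suitable intermediate position
passes through it. We repeat the operation for larger and larger finite
sets of differential polynomials.

The analysis of a cut by successive best approximations and logarithmic
derivatives is due to Aschenbrenner, van den Dries and van der Hoeven
\cite{ADH17,ADH23}, and gluing by cut-off functions also appears in
\cite{ADH23}. We use two of their theorems without proof, stated below
as Facts \ref{fact:adh} and \ref{fact:immediate}. The second one deals
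with the paths that stop after finitely many steps.

\tableofcontents

\section{Hardy fields}

\subsection{Germs}

All germs are taken at $+\infty$, and $x$ denotes the identity. The
elements of a Hardy field are, for each $r$, of class $C^{r}$ on some
half-line. We use the same letter for a germ and for a representative.
When we say that $T\in\R$ is \textbf{large}, we mean in particular that
the finitely many germs under discussion are as differentiable as
needed on $[T,\infty)$, and that the finitely many relations among them
that we use hold pointwise there.

We write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, $f\sim g$
for $f-g\prec g$, and $f>\R$ if $f$ tends to $+\infty$. If $f,g$ lie in
a Hardy field, then $f>\R$ implies $f'>0$, and l'H\^opital's rule gives
\begin{gather}
  f\preceq g\prec1\ \Rightarrow\ f'\preceq g',\qquad
  f\preceq1\prec g\ \Rightarrow\ f'\prec g',\label{eq:hop1}\\
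  f\succ1\text{ and }f'\prec g'\ \Rightarrow\ f\prec g.\label{eq:hop2}
\end{gather}
The ring of differential polynomials over a Hardy field $H$ is denoted
by $H\{Y\}$.

\subsection{Maximal Hardy fields}

Every Hardy field is contained in a maximal one. A maximal Hardy field
$M$ contains $\R$ and $x$, is real closed, and is closed under $\exp$,
under logarithms of positive elements and under integration
\cite{Ros83}. We write $\Oo:=\{f\in M:f\preceq1\}$.

\begin{fact}[\cite{ADH24a}]\label{fact:adh}
  Let $M$ be a maximal Hardy field. Then $M$ is $\omega$-free and
  newtonian in the sense of \cite{ADH17}. Moreover, if $P\in M\{Y\}$
  takes values of opposite signs at $f,g\in M$, then $P$ has a zero in
  $M$ between $f$ and $g$.
\end{fact}

The first assertion will only be used through Fact
\ref{fact:immediate}, so we do not recall the definitions.

\subsection{Composition}

We need two results of Boshernitzan. We include the short proof of the
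second.

\begin{fact}[\cite{Bos82}]\label{fact:dalg}
  Every element of $\E$ is differentially algebraic over $\R$.
\end{fact}

\begin{lem}[\cite{Bos81,Bos82}]\label{lem:composition}
  Let $M$ be a maximal Hardy field, $f\in M$ with $f>\R$, and
  $\varphi\in\E$. Then $\varphi\circ f\in M$.
\end{lem}
\begin{proof}
  Since $(g\circ f\inv)'=(g'/f')\circ f\inv$, the field $M\circ f\inv$
  is a Hardy field. It contains $f\inv$. Let $L$ be a maximal Hardy
  field extending it. For the same reason $L\circ f$ is a Hardy field.
  It contains $M$, hence it equals $M$, and it contains
  $\varphi\circ f$.
\end{proof}

\section{Cuts}

In this section and the next two, $M$ is a fixed maximal Hardy field.

\subsection{Ball cuts}

A \textbf{cut} is a partition $p=(A,B)$ of $M$ with $A<B$, where one of
the two \textbf{sides} $A$, $B$ may be empty. A \textbf{neighborhood}
of $p$ is an interval $J=(a^{-},a^{+})$ of $M$ with $a^{-}\in A$ and
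$a^{+}\in B$, except that $a^{-}=-\infty$ if $A$ is empty and
$a^{+}=+\infty$ if $B$ is empty. For large $x$ we write $J(x)$ for the
real interval $(a^{-}(x),a^{+}(x))$.

The \textbf{breadth} of $p$ is $\{g\in M:A+g=A\}$. It is a convex
additive subgroup of $M$. Note that convex subgroups are closed under
multiplication by $\Oo$.

\begin{defn}
  Given $b\in M$ and a convex subgroup $G$, let $(b+G)^{+}$ and
  $(b+G)^{-}$ be the cuts lying immediately above and immediately below
  the coset $b+G$. They are called \textbf{ball cuts}, and their
  breadth is $G$. We allow $G=\{0\}$ and $G=M$. All the other cuts are
  called \textbf{immediate}.
\end{defn}

In particular, both sides of an immediate cut are non-empty.

\begin{lem}\label{lem:distance}
  Let $p$ be an immediate cut.
  \begin{enumerate}
  \item For every $a\in M$ there is $d(a)\in M$ such that $a+d(a)$ lies
    on the same side of $p$ as $a$, while $a+2d(a)$ lies on the other
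    side. In particular, $d(a)$ is not in the breadth of $p$.
  \item For every $a\in M$ there is $a_{1}\in M$ with
    $d(a_{1})\prec d(a)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  By symmetry, assume that $a\in A$.

  (1) If $D:=\{d\geq0:a+d\in A\}$ were closed under doubling, then
  $G:=D\cup-D$ would be a convex subgroup and $p=(a+G)^{+}$. So there
  is $d\in D$ with $2d\notin D$.

  (2) Let $d:=d(a)$, $\lambda:=\sup\{\mu\in\R:a+\mu d\in A\}$ and
  $a_{1}:=a+\lambda d$. For every real $\mu>0$, the cut lies between
  $a_{1}-\mu d$ and $a_{1}+\mu d$, whence $|d(a_{1})|<\mu d$.
\end{proof}

\subsection{Immediate cuts}

Near an immediate cut, differential polynomials are asymptotically
constant.

\begin{fact}[{\cite[\S11.4 and Thm.\ 14.0.2]{ADH17}}]\label{fact:immediate}
  Let $p$ be an immediate cut and let $Q\in M\{Y\}$ be non-zero. There
  are a neighborhood $J$ of $p$ and $c\in M\setminus\{0\}$ such that
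  $Q(t)\sim c$ for all $t\in J$.
\end{fact}

Let us explain how to read this off from \cite{ADH17}. Realize $p$ by an
element $\eta$ of an elementary extension of $M$. By Lemma
\ref{lem:distance}, the set of valuations $v(\eta-M)$ has no maximum.
Since $M$ is real closed, $\omega$-free and newtonian, it has no proper
immediate differentially algebraic asymptotic extension
\cite[Thm.\ 14.0.2]{ADH17}. By \cite[Lemma 11.4.8]{ADH17}, it follows
that $Q$ does not ``vanish at $(M,\eta)$''. Hence there are
$a,\mathfrak v\in M$ such that $a-\eta\prec\mathfrak v$, $Q(a)\neq0$, and
$Q(t)\sim Q(a)$ whenever $t\in M$ and $t-a\prec\mathfrak v$. These $t$
include a neighborhood of $p$.

We need a version for functions that are not hardian. Fix a $C^{\infty}$
function $\beta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. Given $\sigma\in M$ with $\sigma>\R$, and $T$ large, let
\[
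  \beta_{\sigma,T}(x):=\beta(\sigma(x)-\sigma(T))\qquad(x\geq T).
\]
This function is $0$ near $T$ and eventually $1$.

\begin{prop}\label{prop:immediate}
  Let $p$ be an immediate cut and let $\mathcal Q$ be a finite set of
  non-zero elements of $M\{Y\}$. There are a neighborhood $V$ of $p$,
  an element $\sigma>\R$ of $M$ and non-zero $c_{Q}\in M$, for
  $Q\in\mathcal Q$, with the following property. Given
  $t,\tilde t\in V$, for all large $T$ and all $\lambda\in[0,1]$ the
  function $\theta:=t+\lambda\beta_{\sigma,T}\cdot(\tilde t-t)$
  satisfies
  \[
    \tfrac12\leq Q(\theta)(x)/c_{Q}(x)\leq2
    \qquad(x\geq T,\ Q\in\mathcal Q).
  \]
\end{prop}
\begin{proof}
  Let $r$ and $d$ bound the orders and the degrees of the elements of
  $\mathcal Q$. Take a neighborhood $J$ on which $Q(t)\sim c_{Q}$ for
  all $Q\in\mathcal Q$. Start from the endpoint of $J$ which is closer
  to $p$ and apply Lemma \ref{lem:distance}(2) twice. We find $a\in M$
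  and $0<w_{1}\prec w$ in $M$ such that $a+w\Oo\subseteq J$ and
  $V:=(a-w_{1},a+w_{1})$ is a neighborhood of $p$. Put
  \[
    D:=rd+1,\qquad\ell:=(w/w_{1})^{1/D},\qquad\sigma:=\log\ell,
    \qquad\delta y:=y'/\sigma'.
  \]

  Write $Q(a+wY)=R(Y,\delta Y,\dots,\delta^{r}Y)$, where $R$ is a
  polynomial over $M$. For real $\mu_{0},\dots,\mu_{r}$, the element
  $y:=\sum_{j}\mu_{j}\ell^{-j}$ is in $\Oo$, so $Q(a+wy)\preceq c_{Q}$.
  By Lagrange interpolation, $Q(a+wy)$ has coefficients
  $\preceq c_{Q}$ as a polynomial in the $\mu_{j}$. Now
  $\delta^{i}y=\sum_{j}(-j)^{i}\mu_{j}\ell^{-j}$, and the matrix
  $((-j)^{i})_{0\leq i,j\leq r}$ is invertible. Therefore, the
  coefficients of $R$ are $\preceq c_{Q}\ell^{rd}$.

  Given $t,\tilde t\in V$, the elements $y_{0}:=(t-a)/w$ and
  $y_{1}:=(\tilde t-a)/w$ are $\preceq\ell^{-D}$. By \eqref{eq:hop1},
  so are all the $\delta^{i}y_{0}$ and $\delta^{i}y_{1}$. The functions
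  $\delta^{i}\beta_{\sigma,T}$ are bounded independently of $T$. Hence
  $y:=(\theta-a)/w$ satisfies $|\delta^{i}y|\leq C\ell^{-D}$ on
  $[T,\infty)$ for $i\leq r$, with $C$ independent of $\lambda$ and of
  the large number $T$. It follows that
  $|Q(\theta)-Q(a)|\leq C_{1}|c_{Q}|/\ell$ on $[T,\infty)$, with the
  same uniformity. Since $Q(a)\sim c_{Q}$ and $\ell>\R$, we are done.
\end{proof}

\section{Paths}

\subsection{The path of a cut}

For a convex subgroup $G$ of $M$, let $G':=\{g':g\in G\}$, and let
$\log G$ be the cut whose lower side is $\{t\in M:e^{t}\in G\}$. The
breadth of $\log G$ contains $\Oo$.

\begin{lem}\label{lem:derived}
  Let $G\supseteq\Oo$ be a convex subgroup. Then $G'$ is a non-zero
  convex subgroup. For $u\in M$ we have $u\in G$ if and only if
  $u'\in G'$, and $u'>G'$ implies $u>G$.
\end{lem}
\begin{proof}
  Suppose that $|u'|\leq|g'|$ with $g\in G$. Since $g'$ has constant
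  sign, $|u-u(T)|\leq|g-g(T)|$ on $[T,\infty)$ for large $T$, so
  $u\in G$. As $M$ is closed under integration, this proves convexity
  and the equivalence. Clearly $0\neq(1/x)'\in G'$. If $u'>G'$, then
  $u\notin G$ is unbounded and increasing, hence $u>G$.
\end{proof}

\begin{defn}\label{def:path}
  The \textbf{path} of a cut $p$ is the following sequence of cuts
  $p_{0},p_{1},\dots$, with breadths $G_{0},G_{1},\dots$. We start from
  $p_{0}:=p$. If $p_{i}$ is immediate, we stop, and we say that the
  path has \textbf{length} $i$. Otherwise, we choose $b_{i}\in M$ and
  $\eps_{i}=\pm1$ with $p_{i}=(b_{i}+G_{i})^{\eps_{i}}$, and we let
  \[
    p_{1}:=\log G_{0},\qquad p_{i+1}:=\log G_{i}'\quad(i\geq1).
  \]
\end{defn}

Note that $G_{i}\supseteq\Oo$ for $i\geq1$. We now fix a cut $p$ and its
path.

\begin{prop}\label{prop:path}
  Let $i\geq1$ and suppose that $p_{i}$ is a ball cut.
  \begin{enumerate}
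  \item We have $\exp(G_{i+1})\subseteq G_{i}$, and in particular
    $G_{i+1}\subseteq G_{i}$.
  \item If $G_{i}=\Oo$, then $p_{i+1}$ is immediate.
  \item If $G_{i}$ is closed under $\exp$ and contains an element
    $a>\R$, then $p_{i+1}=(\log a'+G_{i})^{+}$.
  \end{enumerate}
\end{prop}
\begin{proof}
  (1) Let $g\in G_{i+1}$. Unless $g>\R$, we have
  $e^{g}\in\Oo\subseteq G_{i}$. If $g>\R$, then $(e^{-g})'\in G_{i}'$.
  Since $2g$ is in the breadth of $\log G_{i}'$, we have
  $e^{2g}G_{i}'=G_{i}'$. Hence $(e^{g})'=-e^{2g}(e^{-g})'\in G_{i}'$,
  and so $e^{g}\in G_{i}$. The last assertion follows from
  $|g|\leq e^{|g|}$.

  (2) By (1), $G_{i+1}=\Oo$. If $p_{i+1}=(b+\Oo)^{+}$, then
  $\Oo'=e^{b}\Oo$, so $e^{b}=g'$ for some non-zero $g\prec1$. But the
  derivative of $\sqrt{|g|}$ lies in $\Oo'$ and is $\succ g'$, a
  contradiction. If $p_{i+1}=(b+\Oo)^{-}$, then
  $\Oo'=\{y:y\prec e^{b}\}$, so $e^{b}=g'$ for some $g>\R$. But
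  $(\log g)'\prec g'$ although $\log g\notin\Oo$, again a
  contradiction.

  (3) The group $G:=G_{i}$ is a ring, as $|gh|\leq e^{|g|+|h|}$. If
  $g\in G$ and $g>\R$, then $g'=-g^{2}(1/g)'\prec a'g^{2}$ by
  \eqref{eq:hop1}, and $0<a'g\leq(ag)'$. Since these elements $g$
  generate $G$, we get $G'=a'G$. Finally, $e^{t}\in a'G$ if and only if
  $t-\log a'$ is bounded above by an element of $G$.
\end{proof}

We call the path \textbf{stationary} if (3) applies to some $i\geq1$. In
this case we let $s$ be the least such $i$ and we fix $a\in G_{s}$ with
$a>\R$. The path is then infinite, $G_{i}=G_{s}$ for all $i\geq s$, and
we choose
\begin{equation}\label{eq:normal}
  b_{i}=\log a',\qquad\eps_{i}=1\qquad(i>s).
\end{equation}

\begin{cor}\label{cor:stationary}
  If $i\geq1$, $p_{i+1}$ is a ball cut and $G_{i}=G_{i+1}$, then the
  path is stationary and $i\geq s$.
\end{cor}
\begin{proof}
  By Proposition \ref{prop:path}, $G_{i}$ is closed under $\exp$ and
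  different from $\Oo$.
\end{proof}

\subsection{Chains and boxes}

From now on, $n$ denotes the length of the path if this is finite, and
an integer $\geq2$ otherwise.

\begin{defn}\label{def:chain}
  A \textbf{chain} of depth $n$ is a tuple $(t_{0},\dots,t_{n})$ of
  elements of $M$, or of functions on a half-line, such that
  \[
    u_{0}=e^{t_{1}}\quad(\text{if }n\geq1),\qquad
    u_{i}'=e^{t_{i+1}}\quad(1\leq i<n).
  \]
  Here and below, $u_{i}:=\eps_{i}(t_{i}-b_{i})$ whenever $p_{i}$ is a
  ball cut. We call $t_{0}$ the \textbf{head} and $t_{n}$ the
  \textbf{control} of the chain.
\end{defn}

Every element of $M$ is the control of a chain in $M$. Moreover, if the
germ of the control of a chain of functions is in $M$, then so are the
germs of all its entries.

\begin{lem}\label{lem:sides}
  If the controls of two chains in $M$ lie on opposite sides of
  $p_{n}$, then their heads lie on opposite sides of $p_{0}$.
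\end{lem}
\begin{proof}
  Let $i<n$. If $t_{i+1}$ is below $p_{i+1}$, then $u_{i}\in G_{i}$,
  and otherwise $u_{i}>G_{i}$. This is clear for $i=0$, and follows
  from Lemma \ref{lem:derived} for $i\geq1$. In the two cases, $t_{i}$
  lies on opposite sides of $p_{i}$.
\end{proof}

Let $I_{n}:=\{1,\dots,n\}$ if $n\geq1$, and $I_{0}:=\{0\}$.

\begin{defn}\label{def:box}
  A \textbf{box} of depth $n$ is a family $J=(J_{i})_{i\in I_{n}}$,
  where $J_{i}$ is a neighborhood of $p_{i}$, such that:
  \begin{enumerate}
  \item if $p_{i}$ is a ball cut, then
    $J_{i}=b_{i}+\eps_{i}(e_{i},\tilde e_{i})$, where
    $0<e_{i}\in G_{i}$, and $\tilde e_{i}>G_{i}$ (or
    $\tilde e_{i}=\infty$ when $G_{i}=M$); moreover, $e_{i}\in\R$ if
    $G_{i}=\Oo$, and $e_{i}>\R$ otherwise;
  \item if $1\leq i<n$ and $J_{i+1}=(a^{-},a^{+})$, then
    $2e_{i}'\leq\exp(a^{-})$, and $\exp(a^{+})\leq\tilde e_{i}'/2$
    unless $\tilde e_{i}=\infty$.
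  \end{enumerate}
  A chain in $M$ \textbf{lies in} $J$ if $t_{i}\in J_{i}$ for all
  $i\in I_{n}$. An element of $J_{n}$ is \textbf{good} unless $n\geq2$,
  $G_{n-1}=\Oo$ and the element is below $p_{n}$.
\end{defn}

Every box has good elements.

\begin{lem}\label{lem:box}
  Given neighborhoods $V_{i}$ of $p_{i}$, for $i\in I_{n}$, there is a
  box $J$ with $J_{i}\subseteq V_{i}$. A chain in $M$ whose control is
  a good element of $J_{n}$ lies in $J$.
\end{lem}
\begin{proof}
  Choose the $J_{i}$ in increasing order of $i$. Since
  $2e_{i}'\in G_{i}'$ and $\tilde e_{i}'/2>G_{i}'$, condition (2) holds
  for all sufficiently small neighborhoods of $p_{i+1}=\log G_{i}'$.

  For the second assertion we argue by downward induction. Let
  $1\leq i<n$ and $t_{i+1}\in J_{i+1}$. If $\tilde e_{i}\neq\infty$,
  then $(\tilde e_{i}-u_{i})'\geq\tilde e_{i}'/2$, so
  $\tilde e_{i}-u_{i}>\R$. If $G_{i}\neq\Oo$, then
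  $(u_{i}-e_{i})'\geq e_{i}'$, so $u_{i}-e_{i}>\R$. If $G_{i}=\Oo$,
  then $i=n-1$ by Proposition \ref{prop:path}(2). Since the control is
  good, Lemma \ref{lem:derived} gives $u_{i}>\R$, so $u_{i}>e_{i}$ in
  this case too.
\end{proof}

\subsection{Derivatives along a path}

Given a chain, let $Y_{i}:=e^{t_{i+1}}$ for $0\leq i<n$. If $n\geq1$,
then
\begin{equation}\label{eq:system}
  \begin{gathered}
    t_{0}=b_{0}+\eps_{0}Y_{0},\qquad Y_{n-1}'=Y_{n-1}t_{n}',\\
    Y_{i}'=Y_{i}\,(b_{i+1}'+\eps_{i+1}Y_{i+1})\qquad(0\leq i<n-1).
  \end{gathered}
\end{equation}

\begin{lem}\label{lem:expansion}
  Let $P\in M\{Y\}$ be non-zero of order at most $r$. There are a
  non-empty finite set of indices $\alpha\in\N^{n}$ and non-zero
  $Q_{\alpha}\in M\{Y\}$ of order at most $r$ such that
  \[
    P(t_{0})=\sum_{\alpha}Q_{\alpha}(t_{n})\,
    Y_{0}^{\alpha_{0}}\cdots Y_{n-1}^{\alpha_{n-1}}
  \]
  for every chain of $C^{r}$ functions on $[T,\infty)$, with $T$ large.
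  If $n>r$, then $Q_{\alpha}\in M$.
\end{lem}
\begin{proof}
  We may assume that $n\geq1$. Treat the $Y_{i}$ and the derivatives of
  $t_{n}$ as indeterminates and differentiate $t_{0}$ by the rules
  \eqref{eq:system}. For $j<n$, the result $t_{0}^{(j)}$ is
  $\pm Y_{0}\cdots Y_{j}$ plus a polynomial in $Y_{0},\dots,Y_{j-1}$.
  For $j\geq n$, it is $\pm Y_{0}\cdots Y_{n-1}t_{n}^{(j-n+1)}$ plus a
  polynomial in the $Y_{i}$ and in lower derivatives of $t_{n}$. These
  expressions are algebraically independent over $M$, so substituting
  them in $P$ gives a non-zero polynomial.
\end{proof}

The logarithm of the ratio of two monomials in the $Y_{i}$ is a linear
form in $t_{1},\dots,t_{n}$. The next lemma keeps such forms away from
zero. It involves no derivatives.

\begin{lem}\label{lem:separation}
  Let $n\geq1$, $m\in M$, $\gamma\in\Z^{n}\setminus\{0\}$, and let
  $K>0$ and $N\geq4\sum_{i}|\gamma_{i}|$ be real. There are
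  neighborhoods $V_{i}$ of $p_{i}$, for $i\in I_{n}$, such that for all
  large $x$ we have
  \[
    \Bigl|m(x)+\sum_{i=1}^{n}\gamma_{i}\tau_{i}\Bigr|\geq K
  \]
  whenever the real numbers $\tau_{i}\in V_{i}(x)$ satisfy the
  following condition: letting $v_{i}:=\eps_{i}(\tau_{i}-b_{i}(x))$, we
  have $v_{i}\geq Nv_{i+1}$ for all $1\leq i<n$ such that $p_{i+1}$ is
  a ball cut.
\end{lem}
\begin{proof}
  Let $I$ be the set of the $i\in I_{n}$ such that $p_{i}$ is a ball
  cut. We choose $V_{i}$ so that $v_{i}>0$ for $i\in I$. Let
  $\tilde m:=m+\sum_{i\in I}\gamma_{i}b_{i}$, and write the linear form
  as
  \[
    L=\rho+\sum_{i\in I}\gamma_{i}\eps_{i}v_{i}.
  \]
  If $n\in I$ or $\gamma_{n}=0$, then $\rho=\tilde m(x)$, and we put
  $w:=|\tilde m|$. Otherwise $\rho=\tilde m(x)+\gamma_{n}\tau_{n}$. In
  this case let $c:=-\tilde m/\gamma_{n}$, let $V_{n}$ have endpoints
  $c+d(c)$ and $c+2d(c)$ as in Lemma \ref{lem:distance}, and put
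  $w:=|\gamma_{n}d(c)|$. Then $w>\R$, because
  $d(c)\notin G_{n}\supseteq\Oo$. In both cases
  $w(x)\leq|\rho|\leq2w(x)$.

  If $\gamma_{i}=0$ for all $i\in I$, we are in the second case, and
  $|L|\geq w(x)\geq K$ for large $x$. Otherwise, let $j\in I$ be least
  with $\gamma_{j}\neq0$. Note that $v_{i}\leq v_{j}/N$ for all
  $i\in I$ with $i>j$.

  If $w\notin G_{j}$, then $w>\R$, and we can choose $V_{j}$ so that
  $v_{j}<w(x)/N$. We get $|L|\geq\frac34w(x)\geq K$ for large $x$. If
  $w\in G_{j}$, we can choose $V_{j}$ so that $v_{j}>N(w(x)+K)$. We get
  $|L|\geq v_{j}-\frac14v_{j}-2w(x)\geq\frac14v_{j}\geq K$.
\end{proof}

\section{Interpolation}

\subsection{Moving the control}

We keep the cut $p$ and its path. We show that the control of a chain
can be changed without creating zeros of finitely many given
differential polynomials.

\begin{prop}\label{prop:move}
  Let $\Pp$ be a finite set of non-zero elements of $M\{Y\}$ of order
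  at most $r$, where $r\geq1$. Let $n$ be the length of the path if
  this is finite, and $n:=r+1$ otherwise. There are neighborhoods
  $V_{i}$ of $p_{i}$, for $i\in I_{n}$, such that every box $J$ with
  $J_{i}\subseteq V_{i}$ has the following property.

  Let $(t_{i})$ be a chain in $M$ lying in $J$, and let
  $\tilde t\in J_{n}$. For all large $T$ there are chains
  $(t_{i}^{\lambda})$ of $C^{r}$ functions on $[T,\infty)$, indexed by
  $\lambda\in[0,1]$, such that:
  \begin{enumerate}
  \item $t_{0}^{\lambda}$ coincides with $t_{0}$ near $T$, we have
    $t_{0}^{0}=t_{0}$, and $t_{0}^{\lambda}(x)$ is continuous in
    $\lambda$ for each $x$;
  \item the germs of the $t_{i}^{\lambda}$ form a chain in $M$ lying in
    $J$;
  \item $P(t_{0}^{\lambda})(x)\neq0$ for all $x\geq T$ and $P\in\Pp$;
  \item the germ of $t_{n}^{1}$ is $\tilde t$.
  \end{enumerate}
  If $G_{n}=M$, there is also a family indexed by $\lambda\in[0,1)$
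  which satisfies (1)--(3) and
  \begin{enumerate}
  \item[(5)] $\lim_{\lambda\to1}u_{1}^{\lambda}(x)=+\infty$ for all
    large $x$.
  \end{enumerate}
\end{prop}
\begin{proof}
  \emph{The neighborhoods.} Expand each $P\in\Pp$ as in Lemma
  \ref{lem:expansion}. If the path is finite, apply Proposition
  \ref{prop:immediate} to $p_{n}$ and to all the resulting
  $Q_{\alpha}$. This gives a neighborhood of $p_{n}$, an element
  $\sigma$, and elements $c_{\alpha}:=c_{Q_{\alpha}}$. If the path is
  infinite, let $c_{\alpha}:=Q_{\alpha}\in M$, and let $\sigma:=a$ in
  the stationary case and $\sigma:=x$ otherwise.

  Choose $K>0$ so that $e^{K}$ is at least four times the number of
  terms in each expansion. For each pair $\alpha\neq\tilde\alpha$ of
  indices occurring in the same expansion, apply Lemma
  \ref{lem:separation} to $m=\log|c_{\alpha}/c_{\tilde\alpha}|$ and
  $\gamma_{i}=\alpha_{i-1}-\tilde\alpha_{i-1}$, using the same
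  $N\geq4$ for all pairs. Finally, suppose that $1\leq i<n$, that
  $p_{i+1}$ is a ball cut and that $G_{i}\neq G_{i+1}$. Pick
  $e\in G_{i}$ with $e>G_{i+1}$, and take neighborhoods of $p_{i}$ and
  $p_{i+1}$ on which
  \begin{equation}\label{eq:apart}
    u_{i}>Ne,\qquad u_{i+1}<e.
  \end{equation}
  Let $V_{i}$ be the intersection of all the neighborhoods of $p_{i}$
  obtained in this way.

  \emph{The family.} If the path is finite, let
  $t_{n}^{\lambda}:=t_{n}+\lambda\beta_{\sigma,T}\cdot(\tilde t-t_{n})$.
  If it is infinite, let $\tilde u:=\eps_{n}(\tilde t-b_{n})$ and define
  $t_{n}^{\lambda}=b_{n}+\eps_{n}u_{n}^{\lambda}$ by
  \begin{equation}\label{eq:harmonic}
    \frac{1}{u_{n}^{\lambda}}
    =\frac{1-\lambda\beta_{\sigma,T}}{u_{n}}
    +\frac{\lambda\beta_{\sigma,T}}{\tilde u}.
  \end{equation}
  For the additional family in the case $G_{n}=M$, use
  \eqref{eq:harmonic} with $1/\tilde u$ replaced by $0$. The other
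  entries are determined by Definition \ref{def:chain} and by the
  initial conditions $u_{i}^{\lambda}(T)=u_{i}(T)$ for $1\leq i<n$.
  Properties (1) and (4) are clear, and all the germs belong to $M$.

  \emph{The chains stay in the box.} We claim that
  $t_{i}^{\lambda}(x)\in J_{i}(x)$ for all $x\geq T$ and $i\in I_{n}$.
  The control lies between $t_{n}$ and $\tilde t$. In the additional
  family it satisfies $u_{n}^{\lambda}\geq u_{n}$, and there
  $\tilde e_{n}=\infty$. So the claim holds for $i=n$. Suppose that it
  holds for $i+1$, where $i\geq1$. By Definition \ref{def:box}(2), the
  functions $u_{i}^{\lambda}-e_{i}$ and, if $\tilde e_{i}\neq\infty$,
  $\tilde e_{i}-u_{i}^{\lambda}$ are increasing. They are positive at
  $T$, so the claim holds for $i$. This proves (2).

  \emph{The entries stay apart.} We claim that
  \begin{equation}\label{eq:ratio}
    u_{i}^{\lambda}\geq Nu_{i+1}^{\lambda}\quad\text{on }[T,\infty)
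  \end{equation}
  whenever $1\leq i<n$ and $p_{i+1}$ is a ball cut. If
  $G_{i}\neq G_{i+1}$, this follows from \eqref{eq:apart}. By Corollary
  \ref{cor:stationary}, it remains to consider a stationary path and
  $s\leq i<n$. For these indices, \eqref{eq:normal} gives
  \begin{equation}\label{eq:tower}
    (u_{i}^{\lambda})'=a'\exp(u_{i+1}^{\lambda}),
  \end{equation}
  and we have $u_{i+1}^{\lambda}>e_{i+1}$ with $e_{i+1}>\R$. For the
  original chain, \eqref{eq:hop1} yields
  $u_{i+1}'\prec a'u_{i+1}^{2}\prec u_{i}'$, so $u_{i+1}\prec u_{i}$ by
  \eqref{eq:hop2}. Hence \eqref{eq:ratio} holds at the point $T$, and
  it suffices to show that $u_{i}^{\lambda}-Nu_{i+1}^{\lambda}$ has
  non-negative derivative.

  We proceed by downward induction on $i$. The germs $1/u_{n}$ and
  $1/\tilde u$ tend to $0$, their derivatives are $\prec a'$, and
  $|\beta_{a,T}'|\leq a'\max|\beta'|$. Differentiating
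  \eqref{eq:harmonic}, we see that $|(1/u_{n}^{\lambda})'|\leq a'$ on
  $[T,\infty)$ for large $T$ and all $\lambda$. Thus
  \[
    (u_{n-1}^{\lambda}-Nu_{n}^{\lambda})'\geq
    a'\bigl(\exp(u_{n}^{\lambda})-N(u_{n}^{\lambda})^{2}\bigr)\geq0.
  \]
  If $s\leq i<n-1$, the inductive hypothesis gives
  $u_{i+1}^{\lambda}-u_{i+2}^{\lambda}\geq(N-1)u_{i+2}^{\lambda}\geq\log N$,
  and so
  \[
    (u_{i}^{\lambda}-Nu_{i+1}^{\lambda})'=
    a'\bigl(\exp(u_{i+1}^{\lambda})-N\exp(u_{i+2}^{\lambda})\bigr)\geq0.
  \]
  This proves \eqref{eq:ratio}.

  \emph{The dominant term.} Let $P\in\Pp$ and $x\geq T$. In the
  expansion of $P(t_{0}^{\lambda})(x)$, each coefficient
  $Q_{\alpha}(t_{n}^{\lambda})(x)$ is within a factor $2$ of
  $c_{\alpha}(x)$, so no term is zero. By the two claims and Lemma
  \ref{lem:separation}, the absolute values of any two terms differ by
  a factor of at least $e^{K}/4$. By the choice of $K$, the largest
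  term exceeds the sum of the others in absolute value. This proves
  (3).

  Finally, suppose that $G_{n}=M$. Then $G_{1}=M$ by Proposition
  \ref{prop:path}(1), so the path is stationary with $s=1$. Let
  $\beta_{a,T}=1$ on $[T^{*},\infty)$. In the additional family,
  $u_{n}^{\lambda}=u_{n}/(1-\lambda)$ on that half-line. By
  \eqref{eq:tower}, Fatou's lemma and downward induction on $i$, we get
  $u_{i}^{\lambda}(x)\to+\infty$ as $\lambda\to1$, for all $x>T^{*}$
  and $i\geq1$. This proves (5).
\end{proof}

\subsection{Gluing}

We are ready to prove Theorem C.

\begin{thm}\label{thm:interpolation}
  Let $H$ be a countable Hardy field and let $(x_{k})$, $(y_{k})$ be
  sequences of real numbers with $x_{k}\to+\infty$. There is an
  $H$-hardian germ $h$ such that $h(x_{k})=y_{k}$ for infinitely many
  $k$.
\end{thm}
\begin{proof}
  Let $M\supseteq H$ be a maximal Hardy field. We may assume that no
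  element of $M$ has the required property. Fix a non-principal
  ultrafilter $\U$ on $\N$. The elements $f\in M$ with $f(x_{k})<y_{k}$
  for $\U$-almost all $k$ form the lower side of a cut $p$. The
  elements of the upper side satisfy $f(x_{k})>y_{k}$ for $\U$-almost
  all $k$. Consider the path of $p$.

  Enumerate the non-zero elements of $H\{Y\}$ as $P_{1},P_{2},\dots$,
  and let $\Pp_{j}:=\{P_{1},\dots,P_{j}\}$. Choose integers
  $1\leq r_{1}<r_{2}<\cdots$ such that $r_{j}$ bounds the orders in
  $\Pp_{j}$. By Lemma \ref{lem:box}, there are boxes $J^{j}$, of depths
  $n_{1}\leq n_{2}\leq\cdots$, such that $J^{j}$ satisfies Proposition
  \ref{prop:move} for $\Pp_{j}$ and $r_{j}$, and
  $J_{i}^{j+1}\subseteq J_{i}^{j}$ for $i\in I_{n_{j}}$.

  We construct functions $f_{1},f_{2},\dots$ such that the germ o  $f_{j}$ is the head of a chain in $M$ lying in $J^{j}$. Lemma
  \ref{lem:box} provides $f_{1}$. Given $f_{j}$ and its chain
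  $(t_{i})$, write $n:=n_{j}$. We modify $f_{j}$ twice.

  \emph{Passing through a point.} Let $S_{j}\geq j$ be large, and in
  particular larger than all the points $x_{k}$ and all the starting
  points used so far. We apply Proposition \ref{prop:move} with
  $T=S_{j}$.

  Suppose first that $G_{n}\neq M$. Then $J_{n}^{j}$ meets both sides
  of $p_{n}$, and we pick $\tilde t\in J_{n}^{j}$ on the side opposite
  to $t_{n}$. By Lemma \ref{lem:sides}, the germs of $t_{0}^{0}$ and
  $t_{0}^{1}$ lie on opposite sides of $p$. Hence there is $k$ with
  $x_{k}>S_{j}$ such that $y_{k}$ lies between $t_{0}^{0}(x_{k})$ and
  $t_{0}^{1}(x_{k})$.

  Suppose now that $G_{n}=M$, so that $G_{1}=M$, and use the additional
  family. If $\eps_{1}=1$, then $G_{0}=M$, and for $\U$-almost all $k$
  we have
  \[
    u_{0}^{0}(x_{k})<\eps_{0}(y_{k}-b_{0}(x_{k})),\qquad
    \lim_{\lambda\to1}u_{0}^{\lambda}(x_{k})=+\infty.
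  \]
  If $\eps_{1}=-1$, then $G_{0}=\{0\}$, and for $\U$-almost all $k$ we
  have
  \[
    0<\eps_{0}(y_{k}-b_{0}(x_{k}))<u_{0}^{0}(x_{k}),\qquad
    \lim_{\lambda\to1}u_{0}^{\lambda}(x_{k})=0.
  \]

  In all cases, the intermediate value theorem gives $k_{j}$ and
  $\lambda$ with $x_{k_{j}}>S_{j}$ and
  $t_{0}^{\lambda}(x_{k_{j}})=y_{k_{j}}$. We replace $f_{j}$ by
  $t_{0}^{\lambda}$ on $[S_{j},\infty)$. The new germ is still the head
  of a chain in $M$ lying in $J^{j}$.

  \emph{Entering the next box.} Take a chain $(\tilde t_{i})$ in $M$ of
  depth $n_{j+1}$ whose control is good for $J^{j+1}$. It lies in
  $J^{j+1}$, so $\tilde t_{n}\in J_{n}^{j}$. Apply Proposition
  \ref{prop:move} to the chain obtained in the previous step, with
  $\tilde t=\tilde t_{n}$ and a large starting point $T>x_{k_{j}}$.
  Replace our function by $t_{0}^{1}$ on $[T,\infty)$, and call the
  result $f_{j+1}$. The germs of $t_{0}^{1},\dots,t_{n}^{1}$, followed
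  by $\tilde t_{n+1},\dots,\tilde t_{n_{j+1}}$, form a chain in $M$
  with good control. By Lemma \ref{lem:box}, it lies in $J^{j+1}$, as
  required.

  \emph{The limit.} The function $f_{j+1}$ agrees with $f_{j}$ up to a
  point beyond $S_{j}$. On $(S_{j},\infty)$ it is of class $C^{r_{j}}$,
  and $P(f_{j+1})$ has no zeros there for $P\in\Pp_{j}$. Since
  $S_{j}\to+\infty$, the sequence $(f_{j})$ stabilizes on bounded
  intervals to a function $h$. We have $h(x_{k_{j}})=y_{k_{j}}$ for all
  $j$. Moreover, $h$ is $C^{r_{j}}$ on $(S_{j},\infty)$, and $P_{j}(h)$
  has no zeros there. Therefore, the germs $P(h)/Q(h)$, with
  $P,Q\in H\{Y\}$ and $Q\neq0$, form a Hardy field containing $H$ and
  $h$.
\end{proof}

\section{Boshernitzan's field}

Theorem A now follows quickly.

\begin{thm}\label{thm:criterion}
  Let $\varphi$ be a real function on a half-line. Its germ belongs to
  $\E$ if and only if, for every hardian germ $h$, the difference
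  $\varphi-h$ is eventually zero or eventually non-zero.
\end{thm}
\begin{proof}
  If $\varphi\in\E$, then $\varphi-h$ belongs to any maximal Hardy
  field containing $h$.

  Conversely, let $M$ be a maximal Hardy field and let $H\subseteq M$
  be a countable Hardy field. By Theorem \ref{thm:interpolation}, there
  is an $H$-hardian $h$ with $h(k)=\varphi(k)$ for infinitely many
  $k\in\N$. By hypothesis, $\varphi$ and $h$ have the same germ. So $H$
  and $\varphi$ generate a Hardy field. The directed union of these
  fields, as $H$ varies, is a Hardy field containing $M$ and $\varphi$.
  Hence $\varphi\in M$.
\end{proof}

\begin{thm}\label{thm:group}
  The germs $\varphi\in\E$ with $\varphi>\R$ form a group under
  composition.
\end{thm}
\begin{proof}
  Closure under composition follows from Lemma \ref{lem:composition}.
  Let $\varphi\in\E$ with $\varphi>\R$, and let $h$ be hardian. If $h$
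  is bounded above, then $h<\varphi\inv$. Otherwise $h>\R$, and
  $\varphi\circ h-x$ is hardian by Lemma \ref{lem:composition}. So it
  is eventually zero or eventually non-zero, and the same holds for
  $h-\varphi\inv$. By Theorem \ref{thm:criterion}, $\varphi\inv\in\E$.
\end{proof}

\section{O-minimality}

\subsection{Non-oscillating sets}

We refer to \cite{vdD98} for the basic theory of o-minimal structures.
In the definition of a non-oscillating set, it clearly suffices to
consider tuples from maximal Hardy fields.

\begin{thm}\label{thm:omin}
  The non-oscillating sets are exactly the definable sets of an
  o-minimal expansion $\RE$ of the real field.
\end{thm}
\begin{proof}
  The class of non-oscillating sets is closed under Boolean operations,
  cartesian products and permutations of coordinates. It contains the
  semialgebraic sets, because maximal Hardy fields contain $\R$.

  Let $S\subseteq\R^{n+1}$ be non-oscillating, and let $\pi(S)$ be its
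  projection to the first $n$ coordinates. Let $f=(f_{1},\dots,f_{n})$
  be a tuple from a Hardy field, and suppose that $f(x_{k})\in\pi(S)$
  along a sequence $x_{k}\to+\infty$. Choose $y_{k}$ with
  $(f(x_{k}),y_{k})\in S$, and apply Theorem \ref{thm:interpolation} to
  the countable Hardy field generated by $f_{1},\dots,f_{n}$. We obtain
  a tuple $(f,h)$ from a Hardy field such that $(f(x),h(x))\in S$ for
  arbitrarily large $x$, and therefore for all large $x$. So
  $f(x)\in\pi(S)$ eventually, and $\pi(S)$ is non-oscillating.

  Finally, let $S\subseteq\R$ be non-oscillating. Testing $S$ on the
  germs $\pm x$ and $c\pm1/x$, for $c\in\R$, we see that its boundary
  has no accumulation point in $[-\infty,+\infty]$. Hence the boundary
  is finite.
\end{proof}

\subsection{Definable germs}

We can now identify the Hardy field of $\RE$.

\begin{prop}\label{prop:model}
  Let $M$ be a maximal Hardy field. If $F:\R^{n}\to\R$ is definable in
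  $\RE$ and $f\in M^{n}$, then $F\circ f\in M$. When the definable sets
  are interpreted by eventual membership, $M$ is an elementary
  extension of $\RE$.
\end{prop}
\begin{proof}
  Let $L\supseteq M$ be the ring of all the germs $F\circ f$. Each of
  them is eventually zero or eventually non-zero, so $L$ is a field.
  Given $r\geq1$, decompose $\R^{n}$ into finitely many $C^{r}$ cells
  on which $F$ is $C^{r}$. The point $f(x)$ eventually stays in one
  cell $C$. Hence $F\circ f$ is eventually $C^{r}$, and its derivative
  is obtained by applying to $(f,f')$ the differential of $F|_{C}$,
  which is definable. Thus $L$ is a Hardy field, and $L=M$.

  By induction on formulas, a formula holds of $f$ in $M$ if and only
  if it holds of $f(x)$ for all large $x$. The existential step follows
  from definable choice and the first assertion.
\end{proof}

Lemma \ref{lem:composition} lets us apply an element of $\E$ to
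infinite germs. We also need to apply it to finite ones.

\begin{lem}\label{lem:finite}
  Let $\varphi\in\E$. There is $T\in\R$ such that
  $\varphi(b+\eps/x)\in\E$ for all real $b\geq T$ and $\eps=\pm1$.
\end{lem}
\begin{proof}
  We may assume that $\varphi$ is not constant. By Fact
  \ref{fact:dalg}, there is a non-zero $P\in\R[X_{0},\dots,X_{r}]$ with
  $P(\varphi,\dots,\varphi^{(r)})=0$. Take $r$ minimal, and then the
  degree in $X_{r}$ minimal. Then $r\geq1$, and
  $R:=\partial P/\partial X_{r}$ does not vanish at the germ $\varphi$.
  Choose $T$ so that on $(T-1,\infty)$ the function $\varphi$ is
  $C^{r}$, solves the equation, and satisfies
  $R(\varphi,\dots,\varphi^{(r)})\neq0$ everywhere.

  Fix $b\geq T$, $\eps=\pm1$ and a maximal Hardy field $M$. Let
  $\tau:=\eps/x$, $\delta y:=y'/\tau'$, $c_{i}:=\varphi^{(i)}(b)$ and
  \[
    y_{0}:=\sum_{i=0}^{r}c_{i}\frac{\tau^{i}}{i!},\qquad
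    y_{\pm}:=y_{0}\pm x^{-r-1/2}.
  \]
  We have $\delta^{i}y_{\pm}=c_{i}+O(1/x)$ for $i<r$, and
  $\delta^{r}y_{\pm}=c_{r}\pm\kappa x^{-1/2}$ for some real
  $\kappa\neq0$. Therefore,
  \[
    P(y_{\pm},\delta y_{\pm},\dots,\delta^{r}y_{\pm})\sim
    \pm\kappa R(c_{0},\dots,c_{r})\,x^{-1/2}.
  \]
  By Fact \ref{fact:adh}, there is $y\in M$ between $y_{-}$ and $y_{+}$
  with $P(y,\delta y,\dots,\delta^{r}y)=0$. By \eqref{eq:hop1}, for
  $i\leq r$ we have $\delta^{i}(y-y_{0})\preceq x^{i-r-1/2}$, so
  $\delta^{i}y$ tends to $c_{i}$.

  Near $(c_{0},\dots,c_{r})$, the equation $P=0$ is equivalent to
  $X_{r}=F(X_{0},\dots,X_{r-1})$ with $F$ analytic. As functions of
  $\tau$, both $y$ and $\varphi(b+\tau)$ solve the corresponding
  differential equation on one side of $\tau=0$, with the same initial
  values. By uniqueness, $\varphi(b+\eps/x)=y\in M$.
\end{proof}

\begin{thm}\label{thm:germs}
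  A germ belongs to $\E$ if and only if it has a representative
  definable in $\RE$.
\end{thm}
\begin{proof}
  Definable germs belong to $\E$ by Proposition \ref{prop:model},
  applied to $f=x$.

  Conversely, let $\varphi\in\E$ and take $T$ as in Lemma
  \ref{lem:finite}. We show that the graph of $\varphi$ over
  $[T,\infty)$ is non-oscillating. It suffices to check that
  $\varphi\circ f\in M$ whenever $M$ is a maximal Hardy field, $f\in M$
  and $f\geq T$. This is trivial if $f$ is constant, and it is Lemma
  \ref{lem:composition} if $f>\R$. In the remaining case,
  $f=b+\eps/g$ for some real $b\geq T$, $\eps=\pm1$ and $g\in M$ with
  $g>\R$. Then $\varphi\circ f=\varphi(b+\eps/x)\circ g\in M$ by Lemmas
  \ref{lem:finite} and \ref{lem:composition}.
\end{proof}

\subsection{Rolle leaves}

We conclude with the application mentioned in the introduction. Let
$U\subseteq\R^{n}$ be open and let $\omega$ be a nowhere vanishing
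$1$-form of class $C^{1}$ on $U$. Recall from \cite{Spe99} that a
\textbf{Rolle leaf} of $\omega$ is a connected embedded integral
hypersurface $L$ of $\omega=0$, closed in $U$, such that every $C^{1}$
curve in $U$ with both endpoints on $L$ is somewhere tangent to
$\ker\omega$.

\begin{cor}\label{cor:rolle}
  If $U$ and $\omega$ are definable in $\RE$, then so is every Rolle
  leaf of $\omega$. In particular, $\RE$ expands the Pfaffian closure
  of the real field.
\end{cor}
\begin{proof}
  Let $M$ be a maximal Hardy field and $f\in M^{n}$, and suppose that
  $f(x)$ lies on the Rolle leaf $L$ for arbitrarily large $x$. Then
  $f(x)\in U$ eventually, and the germ $\omega_{f}(f')$ belongs to $M$
  by Proposition \ref{prop:model}. By the Rolle property it has
  arbitrarily large zeros, so it is zero. Thus $f$ is tangent to
  $\ker\omega$ on a half-line. The set of the $x$ in this half-line
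  with $f(x)\in L$ is non-empty and closed, and it is open by
  uniqueness of solutions of differential equations. Hence $f(x)\in L$
  eventually.
\end{proof}

\begin{rem}
  Suppose that the definable functions of some expansion of the real
  field map every maximal Hardy field into itself. Applying this to
  characteristic functions, we see that its definable sets are
  non-oscillating. So $\RE$ is the largest structure with this
  property, and all such structures are o-minimal.
\end{rem}

\begin{thebibliography}{ADH24b}

\bibitem[ADH17]{ADH17}
M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven,
\emph{Asymptotic differential algebra and model theory of transseries},
Ann. of Math. Stud. 195, Princeton University Press, 2017.

\bibitem[ADH23]{ADH23}
M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven,
\emph{Filling gaps in Hardy fields}, preprint, 2023.

\bibitem[ADH24a]{ADH24a}
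M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven,
\emph{The theory of maximal Hardy fields}, arXiv:2408.05232.

\bibitem[ADH24b]{ADH24b}
M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven,
\emph{Relative differential closure in Hardy fields}, preprint, 2024.

\bibitem[BM18]{BM18}
A.~Berarducci and V.~Mantova,
\emph{Surreal numbers, derivations and transseries},
J. Eur. Math. Soc. \textbf{20} (2018), 339--390.

\bibitem[Bos81]{Bos81}
M.~Boshernitzan,
\emph{An extension of Hardy's class $L$ of ``orders of infinity''},
J. Analyse Math. \textbf{39} (1981), 235--255.

\bibitem[Bos82]{Bos82}
M.~Boshernitzan, \emph{New ``orders of infinity''},
J. Analyse Math. \textbf{41} (1982), 130--167.

\bibitem[Bos86]{Bos86}
M.~Boshernitzan,
\emph{Hardy fields and existence of transexponential functions},
Aequationes Math. \textbf{30} (1986), 258--280.

\bibitem[vdD98]{vdD98}
L.~van den Dries, \emph{Tame topology and o-minimal structures},
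London Math. Soc. Lecture Note Ser. 248, Cambridge University Press, 1998.

\bibitem[Ros83]{Ros83}
M.~Rosenlicht, \emph{Hardy fields},
J. Math. Anal. Appl. \textbf{93} (1983), 297--311.

\bibitem[Sch01]{Sch01}
M.~C. Schmeling, \emph{Corps de transs\'eries},
Ph.D. thesis, Universit\'e Paris VII, 2001.

\bibitem[Sj\"o71]{Sjo71}
G.~Sj\"odin, \emph{Hardy-fields}, Ark. Mat. \textbf{8} (1971), 217--237.

\bibitem[Spe99]{Spe99}
P.~Speissegger, \emph{The Pfaffian closure of an o-minimal structure},
J. Reine Angew. Math. \textbf{508} (1999), 189--211.

\bibitem[Wil96]{Wil96}
A.~J. Wilkie, \emph{Model completeness results for expansions of the
ordered field of real numbers by restricted Pfaffian functions and the
exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\bibitem[Wil99]{Wil99}
A.~J. Wilkie, \emph{A theorem of the complement and some new o-minimal
structures}, Selecta Math. (N.S.) \textbf{5} (1999), 397--421.

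\end{thebibliography}

\end{document}
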